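\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\sH}{\mathsf H}
\newcommand{\su}{\mathsf u}
\newcommand{\sk}{\mathsf k}
\newcommand{\sfc}{\mathsf c}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
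\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}
\title[Most local systems do not come from abelian varieties]{Most local systems on a proper curve do not come from abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a smooth projective curve of genus at least two over $\Fq$, with $q$ odd, and a rank $n$ larger than an absolute constant. We prove that, as $m\to\infty$, almost none of the geometrically irreducible rank $n$ local systems on the curve over $\mathbb F_{q^m}$ come from abelian varieties. This confirms, for such curves and ranks, an expectation of Brommer-Wierig and Lam. We show that almost all of these local systems have monodromy containing $\mathrm{SL}_n$, and $p$-adic slopes spread over an interval of length at least a constant times $n^{1/3}$. The proof rests on an equidistribution theorem for Frobenius acting on the moduli space of $p$-adic connections.
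\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the result}
Let $X$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a finite field $\Fq$ of characteristic $p$, and let $\ell\neq p$ be a prime. A $\overline\Q_\ell$-local system \emph{comes from a family of abelian varieties} if it lies in the Tannakian category generated by the first cohomology of an abelian scheme. Brommer-Wierig and Lam \cite{BL} found local systems of geometric origin without this property, after removing finitely many points from $X$. They ask whether the punctures are needed, and they expect that on a fixed hyperbolic curve \emph{most} local systems of geometric origin do not come from abelian varieties \cite[\S1.2]{BL}.

We count local systems as Drinfeld and Deligne do. Let $\cS(m)$ be the set of geometrically irreducible rank $n$ local systems on $X_{\mathbb F_{q^m}}$ with determinant of finite order, up to geometrically constant twists. By Yu \cite[Thm.~1.1]{Yu},
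\begin{equation}\label{eq:yu}
|\cS(m)|\sim q^{md}\quad(m\to\infty),\qquad d=n^2(g-1)+1.
\end{equation}
Fix a valuation $v$ on $\overline\Q$ with $v(p)=1$. The \emph{slopes} of $\pi\in\cS(m)$ at a closed point $x$ are the numbers $v(\alpha)/[\kappa(x):\mathbb F_p]$, where $\alpha$ runs over the Frobenius eigenvalues. The \emph{width} of $\pi$ is the largest difference between two slopes at the same point. By \cite{Abe} and the semicontinuity of Newton polygons, it is attained at all but finitely many points.

\begin{thm}\label{thm:main}
There are absolute constants $c_0>0$ and $n_0$ with the following property. Suppose that $p$ is odd and $n\ge n_0$. Then there is $\epsilon=\epsilon(X,n)>0$ such that, for all large $m$, all but a proportion $e^{-\epsilon\sqrt m}$ of the $\pi\in\cS(m)$ satisfy:
\begin{enumerate}[(i)]
\item the geometric monodromy group of $\pi$ contains $\mathrm{SL}_n$;
\item the width of $\pi$ is greater than $c_0n^{1/3}$;
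\item $\pi$ does not come from a family of abelian varieties. More generally, for no non-constant map from a smooth curve $U$ and no smooth proper $a\colon Y\to U$ does $\pi|_U$ lie in the Tannakian category generated by the $\mathrm R^ja_*\overline\Q_\ell$ with $j\le c_0n^{1/3}$.
\end{enumerate}
\end{thm}

By L.~Lafforgue \cite{Laf}, every $\pi\in\cS(m)$ is of geometric origin, in the usual sense that it occurs in the cohomology of a family over a dense open subset. Pushing forward to $X$ therefore also answers \cite[Question 1.2.1]{BL}, understood in this sense, for proper curves in odd characteristic.

\subsection{Discussions: upper versus lower bounds for slopes}
The examples of \cite{BL} are pulled back from hypergeometric local systems, whose slopes can be computed. That construction is not available on a proper curve. The general results on slopes that we know of are upper bounds: for instance, the width is at most $n-1$ by Drinfeld and Kedlaya \cite{DK}. Part (ii) is a lower bound valid for almost every local system, or equivalently for almost every unramified cusp form on $\mathrm{GL}_n$. Part (iii) follows from (i) and (ii) by the argument of \cite[Prop.~3.1.2]{BL}.

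Deligne \cite{Del} proposed viewing $\cS(m)$ as the set of fixed points of Frobenius on a space of $p$-adic connections. Abe and Yu \cite{AY} recently constructed this map and proved a Lefschetz formula for it; see also \cite{EG}. We need to know where the fixed points lie. The dynamics we use is a form of the Higgs--de Rham flow of \cite{LSZ}. Our estimates adapt the Chern--Levine--Nirenberg inequality and the comparison principle of pluripotential theory, guided by the dynamics of H\'enon maps \cite{BLS}.

Some restriction on $n$ is to be expected, since rank two local systems conjecturally all come from abelian varieties (Krishnamoorthy; see \cite[\S1.2]{BL}). We have not computed $n_0$. We do not treat $p=2$, nor the limit in which $m$ is fixed and $n$ grows.

\subsection{Sketch of proof}
The crystalline companion of $\pi$ has a periodic Frobenius orbit, and each point of the orbit reduces to a nilpotent Higgs bundle. We evaluate non-abelian theta functions along the orbit. Such a function has a \emph{weight}, namely its degree in the connection.

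Our criterion says that if $\pi$ has width at most $w$, then theta functions of level $k$ and weight much larger than $k(g-1)(nw)^{3/2}$ are $p$-adically small at most points of the orbit. On the other hand, on the nilpotent cone a positive proportion of theta functions have weight of order $k(g-1)n^2$. Comparing these two quantities gives the exponent $1/3$.

We then show that Frobenius spreads any piece of an orbit over the nilpotent cone according to the class of a Hitchin fibre. So each time we require these functions to be small, we lose a definite fraction of the volume. Finally, Rankin--Selberg $L$-functions and the product formula separate the fixed points well enough to turn this bound on volume into a bound on their number.

\subsection{Notation}
From now on $p$ is odd and $q^m=p^f$. We embed $\overline\Q$ in $\overline\Q_p$ using $v$, and logarithms are to base $p$. Let $K$ be a finite extension of $W(\Fpbar)[1/p]$, enlarged when needed, with ring of integers $\cO$ and uniformizer $\varpi$. Fix $\tau\in K$ with $v(\tau)=1/6$, and put $\lambda=\tau^2$. Two lattices are \emph{within distance} $R$ if each contains $p^R$ times the other. An object is \emph{fixed} if it belongs to a finite list independent of $m$. Unless they are called absolute, constants $C$ and implied constants may depend on fixed objects.

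\section{Reminder on connections and their moduli}

\subsection{Lattices}
Let $X_0=X_{\Fpbar}$, and index its Frobenius twists so that the relative Frobenius is $F\colon X_{i+1}\to X_i$. A closed point of $X$ of degree prime to $n$ gives finite sets $\Sigma_i\subset X_i$. Lift $(X_i,\Sigma_i)$ to $(\cX_i,\Sigma_i)$ over $W(\Fpbar)$, with period $\log q$ in $i$, and choose $x_i\in\Sigma_i$ with $F(x_{i+1})=x_i$ on the special fibre. These data are periodic, and we often omit $i$.

A \emph{connection} is a rank $n$ vector bundle $\cE$ with connection $\nabla$ on $\cX_K$. A \emph{lattice} is an extension of $\cE$ to a vector bundle $L$ on $\cX_\cO$. It is determined by its stalk at the generic point of the special fibre. It is a \emph{$t$-lattice} if $t\nabla$ preserves it. When $v(t)>0$, its reduction $\bar L$ is then a Higgs bundle of degree zero, and we call $L$ semistable if $\bar L$ is.

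For $L\subset L'$, let $\len(L'/L)$ be $v(\varpi)$ times the generic length, and put $\deg(L'/L)=v(\varpi)\chi((L'/L)((g-1)x))$. The filtration by $\varpi$-power torsion has graded pieces contained in $\bar L$, so
\begin{equation}\label{eq:deg}
\deg(L'/L)\le\mu_{\max}(\bar L)\len(L'/L).
\end{equation}
Here $\mu_{\max}$ refers to the underlying bundle. Put
\[
\theta(L)=\det \mathrm R\Gamma(L((g-1)x))^{-1}.
\]
Then $\theta(L')=c\,\theta(L)$ with $v(c)=\deg(L'/L)$. Langton's algorithm \cite[\S5]{Lan} repeatedly enlarges a $t$-lattice along its maximal destabilizing Higgs subbundle. Hence every $t$-lattice $L$ lies in a semistable $t$-lattice $\Lambda$ with
\begin{equation}\label{eq:langton}
\theta(\Lambda)\subset\theta(L).
\end{equation}

Since $v(p/\lambda)>1/(p-1)$, the pullbacks of a $\lambda$-lattice $L$ by local lifts of $F$ glue by Taylor's formula. The result $F^*L$ is a $1$-lattice, with reduction $F^*\bar L$, in a connection $F^*\cE$. This works in families, and identifies the fibre of $F^*L$ at a lift of $y$ with that of $L$ at a lift of $F(y)$. For a local coordinate vector field $\partial$ put
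\[
\rho(\cE)=\tfrac1{p-1}+\log|\nabla_\partial|_{\mathrm{sp}}\ge0,\qquad \rho_0=\tfrac1{p-1}+\tfrac13,
\]
using the spectral norm at the generic point of the special fibre. Thus $p^{-\rho}$ is the generic radius of convergence.

\begin{lem}\label{lem:descent}
If $\cE$ has a $\lambda$-lattice, then $\rho(\cE)\le\rho_0$ and $\rho(F^*\cE)=\rho(\cE)/p$. Every subconnection of $F^*\cE$ comes from $\cE$, and $F^*$ is fully faithful on such connections.
\end{lem}

\begin{proof}
The inequality is clear. As $\rho_0<p/(p-1)$, the equality is the Christol--Dwork theorem \cite[\S\S10.3--10.4]{Ked}. Take a local lift $z\mapsto z^p$, with $z$ a unit. Since $\rho(F^*\cE)<1/(p-1)$, the action of $\mu_p$ on $F^*\cE$ is given by convergent Taylor series. It therefore preserves subconnections, which descend uniquely and glue. For full faithfulness, apply this to graphs.
\end{proof}

\subsection{Moduli spaces}
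Let $M_{\mathrm{Hod}}\to\mathbb A^1_\cO$ be the quasi-projective moduli scheme of semistable $t$-connections of rank $n$ and degree zero \cite{Sim,Lan}. A power of $\theta$ descends to it as the ample GIT polarization. A section $\sigma$ of $\theta^k$ has \emph{weight} $j$ if $\sigma(L,st\nabla)=s^j\sigma(L,t\nabla)$. Forming these quotients commutes with base change up to universal homeomorphisms that are isomorphisms on the stable locus, and we ignore the difference.

Let $M$ be the fibre at $t=\lambda$. Its special fibre is the moduli space of Higgs bundles. The nilpotent cone $\cN$ in it is projective of dimension $d$. (The usual proof, from the Bia\l ynicki-Birula decomposition and the symplectic form of weight one, works in every characteristic.) Specializing a smooth Hitchin fibre from characteristic zero gives an effective $d$-cycle $\sH$ on $\cN$, with $\theta^d\cdot\sH=d!$. It is the refined fibre of the Hitchin map over the origin. The component $\cN_0$ on which the Higgs field vanishes occurs in it with positive multiplicity.

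A \emph{linear system} $\sigma$ of level $k$ is a finite set of sections of $\theta^k$ on $M$. For a $d$-dimensional component $V$ of $\cN$, let $\vol_\sigma(V)$ be $k^{-d}$ times the self-intersection of the moving part of $\sigma|_V$, computed after blowing up the base ideal. Extend this linearly to cycles. The \emph{density} of $\sigma$ is $\vol_\sigma(\sH)/d!\in[0,1]$.

To have a universal bundle, we add full flags at the points of $\Sigma$, with small generic parabolic weights that are the same at each point. As $|\Sigma|$ is prime to $n$, semistable implies stable. We get a fine moduli scheme $\tM$, projective over $M$. Its fibre over an irreducible connection is a product of flag varieties, of dimension $d'=|\Sigma|\binom n2$. We normalize the universal bundle $\cV$ by trivializing the first line of the flag at $x$. The \emph{flag classes} are $c_1(\mathcal L)-c_1(\cV_y)/n$, for $\mathcal L$ a graded piece of the flag at $y\in\Sigma$. For a suitable rational combination $\xi$ of them, $\omega=\theta+\xi$ is ample. Let $\widetilde\cN$ be the preimage of $\cN$.

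\subsection{The Frobenius map}
Let $Z_i$ be the Raynaud generic fibre of the closure in $\tM_i$ of the locus of irreducible connections. It has pure dimension $e=2d+d'$. By Lemma~\ref{lem:descent} and Langton's theorem, $F^*$ defines an injective rigid analytic map $\Phi\colon Z_i\to Z_{i+1}$. Its image reduces into $\widetilde\cN$, because $\rho<\rho_0$ there. Put $Z=Z_0$.

We work on sufficiently fine normalized formal models. A \emph{class} is a $\Q$-line bundle on a model. It is \emph{nef} if it has non-negative degree on all complete curves in the special fibre, and $\equiv$ means equality of these degrees. A \emph{model function} $u$ is the valuation of a vertical $\Q$-Cartier divisor, whose class we denote by $[u]$. Model functions are bounded and closed under $\min$ and $\max$. In an equation between classes, $O(R)$ means $[u]$ with $|u|\ll R$.

Write $\cV_i,\theta_i,\omega_i$ for the pullbacks of $\cV,\theta,\omega$ by $\Phi^i$. By quasi-compactness, $F^*\cV_i$ and $\cV_{i+1}$ are within bounded distance.

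All semistable $\lambda$-lattices $\Lambda$ of a connection have the same $\theta(\Lambda)$, because a power of $\theta$ descends to $M$. Define $\hgt(L)=v(c)$, where $\theta(\Lambda)=c\,\theta(L)$. It is non-negative on $\lambda$-lattices by \eqref{eq:langton}. Put
\[
\delta_i=\hgt(F^*\cV_i),\qquad g_i=\sum_{j=i}^{f-1}p^{i-j-1}\delta_j,\qquad \Theta=p^{-f}\theta_f .
\]
The $\delta_i$ and $g_i$ are model functions with values in a fixed interval $[0,C_1]$. Frobenius multiplies $\deg(L'/L)$ by $p$, as one sees by reducing to the case $\varpi L'\subset L$. So a $\lambda$-lattice $L$ of the connection at time $i$ satisfies
\begin{equation}\label{eq:ht}
\hgt(F^*L)=p\hgt(L)+\delta_i .
\end{equation}
On the special fibre $\theta\equiv-\int_X\ch_2$, by Riemann--Roch. Hence $\theta_{i+1}\equiv p\theta_i-[\delta_i]$, and
\begin{equation}\label{eq:classes}
\theta_i\equiv p^i\Theta+[g_i],\qquad \omega_i\equiv(p^i-1)\Theta+\omega_0+O(i+1),\qquad \Theta^{d+1}\equiv0 .
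\end{equation}
The last relation holds because $\dim\cN=d$.

Given fixed linear systems $\sigma$ of level $k$ on the $M_i$, put
\[
b_i=\min\bigl(v(\sigma\circ\Phi^i)/k,\;C_1+1\bigr)-g_i,
\]
where $v(\sigma)$ is the least valuation of a member of $\sigma$. Then $p^i\Theta-[b_i]$ is nef. We say that $\sigma$ is \emph{small at time $i$} at $z\in Z$ if $b_i(z)\ge1$.

\subsection{Companions}\label{ss:comp}
By Abe \cite[Thm.~4.4.1]{Abe}, each $\pi\in\cS(m)$ has an irreducible crystalline companion with the same Frobenius polynomials. This gives a connection $\cE$ with $\rho(\cE)=0$ and an isomorphism $\phi\colon F^{f*}\cE\to\cE$, whose determinant has slope zero. The connection is semisimple, since its socle is $\phi$-stable. By purity (\cite{KW} in the $p$-adic case), the dimension of the geometric invariants of a tensor construction can be read from its $L$-function. It is thus the same for $\pi$ and $\cE$. In particular $\cE$ is irreducible.

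Choose flags on $\Sigma$ that are permuted by $\phi$, by taking an eigenflag for each orbit. This gives a point $z_\pi\in Z$ fixed by $\Phi^f$. At this point $\phi(\cV_f)=c\,\cV_0$ for a scalar $c$, because $\tM$ is separated. Taking determinants gives $|v(c)|\ll f$.

\section{The criterion}

\subsection{Weights of theta functions}
For a $d$-dimensional component $V$ of $\cN$, let
\[
\nu_V=\lim_{k}k^{-d}\sum_j\dim \mathrm H^0(V,\theta^k)_{\text{weight }j}\cdot\delta_{j/k}.
\]
Summing with the multiplicities of $\sH$ gives a probability measure $\nu$.

\begin{prop}\label{prop:moments}
For $n$ larger than an absolute constant, $\nu$ has mean $\bar t=(g-1)n(n-1)/12$ and variance $O(n^4g)$, with an absolute implied constant.
\end{prop}

Related pushforwards of theta classes, for stable curves, are studied in \cite{BMP}.

\begin{proof}
All constants in this proof are absolute. We use $\Gm$-equivariant Chow groups, with $\su$ the class of a line generated in weight one. Let $h\colon J\to A$ be the Hitchin map in characteristic zero. By specialization and equivariant Riemann--Roch,
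\[
h_*e^\theta=\int e^{t\su}\,d\nu(t)=1+E_1+E_2+\cdots .
\]
To find $E_1$ and $E_2$ we may remove a subset of codimension three from $A$. For large $n$, the spectral curves in $S=T^*X$ realize all $3$-jets at any three points. So we may assume that each is integral, with at most two nodes or a single cusp. Then $J$ is their compactified Jacobian. By Kodaira vanishing, $\mathrm Rh_*\theta=\cO_A$, generated by the canonical section, which has weight zero.

Put $\sk=c_1(\Omega_X)$. The Chern roots of $\Omega_S$ are $\sk$ and $\su-\sk$, and the spectral curve has class $\sfc=n(\sk-\su)$. Let $j\colon A_1\to A$ parametrize curves with a singular point $P$. It is the zero scheme of the $1$-jet of the equation, so localization gives
\[
j_*\alpha=\int_X n(\sfc+\sk)(\sfc+\su-\sk)\,\alpha
\]
for polynomials $\alpha$ in $\sk,\su$. The Hodge bundle $\mathbb E$ of the spectral curves has Chern roots $-(i-1)\su$ with multiplicity $(2i-1)(g-1)$ for $2\le i\le n$; the others are zero. Thus $\Delta=j_*1$ and $\eta=c_1(\mathbb E)$ are
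\[
\Delta=-2(g-1)n(n-1)(2n+1)\su,\qquad \eta=-\tfrac16(g-1)n(n-1)(4n+1)\su .
\]
Call a class on $A_1$ \emph{negligible} if it is a combination of $\sfc$ and $\su$ with bounded coefficients. Its image under $j_*$ is $O(n^4g)\su^2$, and so is $\ch_2(\mathbb E)$.

Let $h_1\colon J_1\to A_1$ be the compactified Jacobian of the curve normalized at $P$. Up to smooth factors, $h$ is locally a product of versal families of nodes or of a cusp (cf.~\cite{FGS}). So $i\colon J_1\to J$ is an immersion of codimension two onto the critical locus, with transverse self-crossings. We have $\ker dh=\mathbb E^\vee$ and $\operatorname{coker}dh=i_*\cO(\sfc)$. Grothendieck--Riemann--Roch for $\theta$, together with the Koszul resolution of $i_*\cO(\sfc)$, gives
\begin{equation}\label{eq:grr}
\td(\mathbb E^\vee)^{-1}=h_*e^\theta+j_*h_{1*}(e^\theta\gamma)+\tfrac1{144}\Delta_2 .
\end{equation}
Here $\gamma=\frac1{12}+\cdots$ is a universal series in $\sfc$ and the Chern classes of the normal bundle $N$ of $i$, and $\Delta_2$ is the class of the binodal locus. The last term comes from the self-crossings, on whose fibres over $A$ these Chern classes are numerically trivial by the next paragraph.

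Pass to the double cover of $A_1$ that orders the points $P_1,P_2$ above $P$, and let $\psi_1,\psi_2$ be their cotangent classes. The ramification divisor is $[P_1=P_2]=\sfc+\su$. Let $\mathcal G$ be the sheaf parametrized by $J_1$, and put $\wp=c_1(\mathcal G_{P_1})-c_1(\mathcal G_{P_2})$. Near $P$ the direct image of $\mathcal G$ on $S$ is presented by a $2\times2$ matrix $G_1\to G_0$, and $J_1\subset J\times S$ is the zero scheme of this matrix. Hence $N=G_1^\vee\otimes G_0-T_S$. By duality,
\[
G_0=\mathcal G|_{P_1+P_2},\qquad G_1^\vee\otimes K_S=(\mathcal G^\vee\otimes\Omega)|_{P_1+P_2},
\]
where $\Omega$ is the dualizing sheaf of the partially normalized curve. So $\gamma$ is a universal series in $\wp,\psi_1,\psi_2,\sfc,\su,\sk$, and $\sk$ enters only through $c_2(S)$. Taking determinants gives $\psi_1+\psi_2=3\sfc+4\su$.

For $s\in\mathbb Z$, translation by $s(P_1-P_2)$ is an automorphism over the base. It changes $\theta$ by $\pm s\wp$ plus a combination of $\psi_1,\psi_2,[P_1=P_2]$, whose coefficients are universal quadratic polynomials in $s$. Compare coefficients of $s$ in the pushforward of the translate of $e^\theta$. For $a\ge1$ we find that $h_{1*}(e^\theta\wp^a)$ has no term of degree zero. Its term of degree one is a universal combination of these three classes, and vanishes for $a>2$. Therefore, in degrees at most one, $h_{1*}(e^\theta\gamma)=\frac1{12}h_{1*}e^\theta$ up to a negligible class.

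In degree one, \eqref{eq:grr} now gives $E_1=\eta/2-\Delta/12=\bar t\su$. The same formula applies to $h_1$. Its Hodge class is $\eta-\sfc-\su$, and its discriminant $\Delta'$ satisfies $j_*\Delta'=2\Delta_2$. By the double point formula, $j^*\Delta-\Delta'$ is the normal class $3\sfc+2\su$ of $j$ plus twice the cuspidal class $2(\sfc+\su)$, so it is negligible. In degree two, \eqref{eq:grr} becomes
\[
\frac{\eta^2}8=E_2+\frac\Delta{12}\Bigl(\frac\eta2-\frac\Delta{12}\Bigr)+\frac{\Delta^2}{288}+O(n^4g)\su^2 .
\]
That is, $E_2=\frac12E_1^2+O(n^4g)\su^2$.
\end{proof}

\begin{cor}\label{cor:system}
There is an absolute $\beta_0\in(0,1)$ with the following property. For $n$ as above and some $k$, there is a linear system of level $k$ and density at least $\beta_0$ consisting of restrictions of sections on $M_{\mathrm{Hod}}$ of weight at least $k\bar t/2$.
\end{cor}

\begin{proof}
The second moment of $\nu$ is at most an absolute constant times $\bar t^2$. By Cauchy--Schwarz, $\nu([\bar t/2,\infty))\ge\nu((\bar t/2,\infty))\ge\beta_0$. On a component $V$, the sections of level $k$ and weight at least $k\bar t/2$, for all $k$, span a finitely generated algebra. Its $k$-th Veronese subalgebra is generated in degree one for $k$ sufficiently divisible. So the system of level $k$ has volume at least $d!\,\nu_V((\bar t/2,\infty))$. For large $k$ its members lift to homogeneous sections on $M_{\mathrm{Hod}}$, by an equivariant projective embedding.
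\end{proof}

\subsection{Small width}

\begin{prop}\label{prop:criterion}
For each $\epsilon>0$ there is $C_\epsilon$, depending only on $\epsilon$, with the following property. Let $\pi\in\cS(m)$ have width at most $w$, where $w\geq1$ is an integer. Then for all but $\epsilon f$ of the $i\in[0,f)$, every section $\sigma$ of $\theta^k$ of weight at least $kt$ satisfies
\[
v(\sigma(\Phi^iz_\pi))/k-g_i(z_\pi)\ge t/6-C_\epsilon(g-1)(nw)^{3/2}.
\]
\end{prop}

\begin{proof}
Implied constants in this proof are absolute. Put $\cE_i=F^{i*}\cE$, and identify $\cE_{i+f}$ with $\cE_i$ using $\phi'=p^{f(w+1)}\phi$. A \emph{chain} is an $f$-periodic sequence of $\tau$-lattices $L_i\subset\cE_i$ with $F^*L_i\subset L_{i+1}$. Chains exist: the generic slopes of $\phi'$ are positive, so the sum of the iterated images under $\phi'$ of a $\tau$-lattice is a lattice. Choose a chain over $K$ that minimizes the sum of the $\hgt(L_i)$ over a period. Put $\ell_i=\len(L_i/F^*L_{i-1})$. Taking determinants shows that the average of the $\ell_i$ is $n(w+1)$.

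\emph{Step 1: the Higgs field $\vartheta$ of $\bar L_i$ is nilpotent of order $o_i\ll\sqrt{1+\ell_i}$.} At the generic point choose a basis $e_j$ of $L_i$ such that $c_je_j$ is a basis of $F^*L_{i-1}$, with $c_j\in\cO$. The latter lattice is $\nabla$-stable, so $(\tau\nabla_\partial)^ae_j\in\tau^ac_j^{-1}L_i$. Thus $\vartheta^a$ kills $e_j$ unless $v(c_j)\ge a/6$, and has rank at most $6\ell_i/a$. Hence $o_i\le a+6\ell_i/a$ for every $a\ge1$.

\emph{Step 2: slopes.} For a bundle $Q$, the bundle $F^*F_*Q$ is filtered by the $Q\otimes\Omega^j$ with $0\le j<p$. By adjunction and duality, every bundle $G$ satisfies
\[
\mu_{\min}(F^*G)\ge p(\mu_{\min}(G)-2g+2),\qquad \mu_{\max}(F^*G)\le p(\mu_{\max}(G)+2g-2).
\]
We claim that $\mu_{\max}(\bar L_i)\le S_i:=(2g-2)\sum_{j\ge0}p^{-j}o_{i+j}$.

Suppose that $0\ne G\subset\bar L_i$ has $\mu_{\min}(G)>S_i$. The Higgs subsheaf $G'$ it generates has $\mu_{\min}(G')>S_i-(o_i-1)(2g-2)>0$. The image of $F^*G'$ in $\bar L_{i+1}$ is then zero or has $\mu_{\min}>S_{i+1}$. Iterate, sum the Higgs subsheaves obtained at congruent indices, and saturate. We get a periodic system of Higgs subbundles $G_j\subset\bar L_j$, compatible with Frobenius. Each is zero or of positive degree, and $G_i\ne0$. Enlarging each $L_j$ by $\varpi^{-1}G_j$ gives a chain of smaller total height. This proves the claim.

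\emph{Step 3.} Put $d_i=\deg(L_{i+1}/F^*L_i)$. By \eqref{eq:deg} and Step 2, $d_i\le2pS_i\ell_{i+1}$. By \eqref{eq:ht}, $\hgt(L_{i+1})=p\hgt(L_i)+\delta_i-d_i$. Summing this recursion gives
\[
\hgt(L_i)+g_i\le\sum_{j\ge0}p^{-j-1}d_{i+j}\le2\sum_{j\ge0}p^{-j}S_{i+j}\ell_{i+j+1}.
\]
Let $m_i=\sum_{j\ge0}2^{-j}(1+\ell_{i+j})$. Then $1+\ell_{i+j}\le2^jm_i$. Since $2^{3/2}<p$, the right-hand side is $\ll(g-1)m_i^{3/2}$. The average of the $m_i$ is at most $6nw$, so $m_i\le6nw/\epsilon$ for all but $\epsilon f$ indices.

Finally, let $\sigma$ have weight $j\ge kt$. By \eqref{eq:langton},
\[
\sigma(\cE_i,\lambda\nabla)=\tau^j\sigma(\cE_i,\tau\nabla)\in\tau^j\theta(L_i)^k .
\]
Hence $v(\sigma(\Phi^iz_\pi))/k\ge t/6-\hgt(L_i)$, and the result follows.
\end{proof}

\subsection{Small monodromy}

\begin{lem}\label{lem:monodromy}
There is a linear system of positive density that vanishes at every connection with $\dim\End(\cE^{\otimes2})\ge3$.
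\end{lem}

\begin{proof}
The condition is closed on the stack of semistable $\lambda$-connections, so it has closed image in $M$. It suffices to show that this image does not contain $\cN_0$, since its ideal then gives a system that is birational on $\cN_0$ in high level. By semicontinuity and the irreducibility of the stack of bundles, we need just one bundle $E$ of rank $n$ and degree zero on the special fibre with $\dim\End(E^{\otimes2})=2$.

Take an iterated extension of general line bundles $\mathcal L_1,\dots,\mathcal L_n$ of degree zero, in which the consecutive extension classes $\varepsilon_a\in\mathrm H^1(\mathcal L_a\otimes\mathcal L_{a+1}^{-1})$ are non-zero. This is possible because $g\ge2$. The bundle $\mathcal End(E^{\otimes2})$ is associated with the representation $W=\End((\Fpbar^n)^{\otimes2})$ of the Borel subgroup. Filter it by the height of the weights. Only the weight zero part of the graded bundle has sections, so a global section is determined by its leading term $s\in W_0$.

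The first obstruction to lifting $s$ is $\sum_a\varepsilon_a\otimes[e_a,s]$, where the $e_a$ are the simple root vectors. So $s$ commutes with the $e_a$. As $p>2$, the simple root subgroups act on the tensor square by $1+te_a+t^2e_a^2/2$. Thus $s$ commutes with the Borel subgroup, hence with $\mathrm{GL}_n$. Such $s$ form a space of dimension two.
\end{proof}

\section{Equidistribution}

Throughout this section $R\ge f^2$ is an integer parameter. Implied constants do not depend on it.

\subsection{Intersection numbers}
For a model function $u$ with proper support put $\dv u=\sum_Vu(V)m_VV$. Here $V$ runs over the components of the special fibre, $m_V$ is the multiplicity, and $u(V)$ is the generic value. For a product $S$ of $e$ classes, put $\int uS=\deg(S\cap\dv u)$. This does not depend on the model or on $K$. A product of nef classes thus defines a positive measure on the components \cite{CL}. We use three facts.
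\begin{enumerate}[(a)]
\item If $u,u'$ have proper support, then $\int u[u']S=\int u'[u]S$ (see \cite{Gub}).
\item If $\min(u,u')=0$, the two divisors have disjoint supports. So model functions that agree on a set $\{u''>0\}$ have the same class on every component $V$ with $u''(V)>0$.
\item If $N$ and $N+[u]$ are nef, so is $N+[\max(u,0)]$. Indeed, by (b) no curve lies in the supports of both $\max(u,0)$ and $\max(-u,0)$.
\end{enumerate}
We call $N^+$ a \emph{majorant} of $u$ if $N^+$ and $N^+-[u]$ are nef. By (c), the sum of majorants of several functions is a majorant of their minimum.

\begin{lem}[Exchange]\label{lem:exchange}
Let $0\le\chi\le\chi'\le1$ have proper support, with $\min(\chi,1-\chi')=0$. Let $N^+$ be a majorant of $\chi$ and $S$ a product of $e-1$ nef classes. If $|u|\le c$, then $|\int\chi[u]S|\le2c\int\chi'N^+S$.
\end{lem}

\begin{proof}
Put $u'=\min(c\pm u,2c\chi')$. By (b) and (a),
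\[
\pm\int\chi[u]S=\int\chi[u']S=\int u'[\chi]S\le2c\int\chi'N^+S.\qedhere
\]
\end{proof}

So in an upper bound for an integral of nef classes, we may \emph{exchange} a factor $N+[u]$ for $N+2cN^+$, at the cost of enlarging the cutoff. This also holds on spaces projective over $Z$. Nested cutoffs are produced by
\[
\cut_l(u)=\min(2^lu,2)-\min(2^lu,1),\qquad l\ge1.
\]
If $N$ is a majorant of $u$, then $2^lN-[\min(2^lu,1)]$ is a majorant of $\cut_l(u)$. The index $l$ will always stay bounded.

Let $a_1,\dots,a_n$ be the coefficients of the characteristic polynomial of $\lambda\nabla$ on $\cV_0$ modulo $\lambda$, and put $D=\min(1,\,4n\min_jv(a_j)/j)$.

\begin{lem}\label{lem:D}
The function $D$ has proper support, $-[D]$ is nef, and $D=\min(1,4n(\rho_0-\rho))$. In particular $D=1$ on the image of $\Phi$.
\end{lem}

\begin{proof}
The support lies over $\widetilde\cN$. The coordinates of the $a_j$ are global functions modulo $\lambda$, and $j/4n<v(\lambda)$. So suitable powers of them, together with a power of $p$, generate a multiple of $-[D]$ on the reduced special fibre.

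For the formula, let $A$ be the matrix of $\lambda\nabla_\partial$ and take $c$ with $v(c)=D/4n$. The characteristic polynomial of $A/c$ is integral, so $A/c$ preserves a lattice containing $\cV_0$ and contained in $c^{1-n}\cV_0$. Since $nv(c)<v(\lambda)$, the operator $\lambda\nabla_\partial/c$ also preserves it and has the same reduction. If $D<1$, this reduction is not nilpotent, so the spectral norm is exactly one.
\end{proof}

Put $\chi_l=\cut_l(D)$, with majorant $H_l=-[\min(2^lD,1)]$. For $t\ge1$, a nef class has \emph{size} $t$ if it is $\equiv t'\Theta+c\,\omega_0+O(R)$, with $0\le t'\ll t$ and $0\le c\ll R$. Thus $\theta_i$ and $\omega_i$ have size $p^i$. The letter $T$ will always denote a product of $e-d$ classes taken from $\omega_0$ and the $H_l$.

\begin{lem}\label{lem:size}
If $N_1,\dots,N_e$ have sizes $t_1\ge\dots\ge t_e$, then $\int\chi_lN_1\cdots N_e\ll R^e\,t_1\cdots t_d$.
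\end{lem}

\begin{proof}
Exchange each factor in turn. This leaves products of $\Theta$, $\omega_0$ and the $H_l$, in which $\Theta$ occurs at most $d$ times by \eqref{eq:classes}. Exchanging $\Theta\equiv\theta_0+O(1)$ then leaves fixed integrals.
\end{proof}

\subsection{Tautological classes}
For a family $\cV$ of bundles of degree zero, write $\ch(\cV)e^{-c_1(\cV)/n}=n+\kappa_2+\kappa_3+\cdots$. Let $\iota$ be the pullback of the class of a point in the Jacobian under the determinant map. A \emph{standard class} is the product of $\iota$ with a monomial in
\[
\kappa_j|_y\ (y\in\Sigma),\qquad \int_X\kappa_j,\qquad \int_X\kappa_j\kappa_{j'} .
\]
If it has $s$ factors $\int_X$, then replacing $\cV$ by $F^*\cV$ multiplies it numerically by $p^{g+s}$. Each such factor has degree at least two, except for $\int_X\kappa_2$. So among standard classes of degree $d$ we have $g+s\le d-1$, except for
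\[
\alpha_{\mathrm{top}}=\iota\cdot\Bigl(\int_X\kappa_2\Bigr)^{d-g}.
\]
On a smooth Hitchin fibre, $\cV$ is the direct image of a Poincar\'e bundle. Riemann--Roch shows that $\kappa_2$ has K\"unneth type $(2,2)$ there, and that $\kappa_j=0$ for $j>2$. Hence $\alpha_{\mathrm{top}}$ has non-zero degree on this fibre, and all other standard classes of degree $d$ vanish on it.

\begin{lem}\label{lem:separate}
A $\Q$-cycle of dimension $d+d'$ on $\widetilde\cN$ is determined by its degrees against the products of standard classes and flag classes.
\end{lem}

\begin{proof}
Let $P$ be the moduli scheme over $\cO$ of stable strongly parabolic Higgs bundles with our weights \cite{Yok}. It is smooth of relative dimension $2(d+d')$. The group $\Gm$ contracts it onto its nilpotent cone, which is proper with fibres of dimension $d+d'$ and contains $\widetilde\cN$. So the middle cohomology of a geometric fibre of $P$ is dual to the span of the components of its nilpotent cone. The Bia\l ynicki-Birula decomposition has smooth proper fixed loci, so the generic and special fibres have the same cohomology. It is therefore enough to show that our classes span the middle cohomology over $\mathbb C$.

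Lee and Lee \cite[\S1.1]{LL}, extending Markman \cite{Mar}, prove that the cohomology ring of $P_{\mathbb C}$ is generated by the K\"unneth components of the Chern classes of a universal bundle, together with the Chern classes of the graded pieces of the flags. (They take the degree prime to $n$; an elementary transformation along one flag reduces to that case.) So the ring is generated by the flag classes, the K\"unneth components of the $\kappa_j$, and classes from the Jacobian.

Tensoring by the Jacobian preserves each component of the nilpotent cone, and also the first two kinds of generators. Hence a monomial has degree zero on every component unless its factor from the Jacobian is a multiple of $\iota$. Next, the mapping class group of $(X,\Sigma)$ acts on the middle cohomology through a finite group, because it permutes the components. So this space is a trivial quotient of an algebraic representation of $\mathrm{Sp}_{2g}$, and is spanned by the images of invariants. By the first fundamental theorem for $\mathrm{Sp}_{2g}$, the invariants are spanned by the classes in the statement.
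\end{proof}

\subsection{Convergence to the Hitchin cycle}

\begin{prop}\label{prop:equi}
Let $0\le\varphi\le\chi_l$ be a model function with a majorant of size $t$. For $1\le i\le f$, let $Y_i$ be the $d$-cycle on $\cN$ obtained by pushing $T\cap\dv\varphi$ forward to $M_i$. Then, for some $c\in\Q$, we have coefficientwise
\[
Y_i=c\,\sH+O\bigl(p^{id}(R^{-1}+R^Ctp^{-i})\bigr).
\]
\end{prop}

\begin{proof}
\emph{Step 1: removing the reducible connections.} Let $\cI$ be the ideal of the closure in $\tM_0$ of the reducible locus of the generic fibre, and put $D'=\min(v(\cI)/R,1)$. It has majorant $C\omega_0/R$. We claim that
\[
\int\cut_l(\min(D,D'))\,T\,(p^{-i}\theta_i)^d\ll R^{-1}.
\]
Exchange the factors $p^{-i}\theta_i\equiv\theta_0+O(1)$. They are replaced by fixed classes, or by majorants $H'=2^aC\omega_0/R-[\min(2^aD',1)]$. A fixed measure lives on finitely many components, and $D'\ll1/R$ on them. This bounds the terms with no factor $H'$.

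In the other terms, enlarge the cutoff to a $\chi_a$ and exchange all factors $H'$ but one for fixed classes. By (a) and (b), what remains is $O(1/R)$ plus the integral of a function $\ll D'$ against a fixed signed measure. This proves the claim.

Replace $\varphi$ by $\min(\varphi,1-\cut_1(D'))$. By the claim, this changes $Y_i$ by an effective cycle of degree $\ll p^{id}/R$. The new $\varphi$ still has a majorant of size $t$. It is supported where $v(\cI)\le R$, and we can enlarge it through nested cutoffs supported where $v(\cI)\ll R$, with majorants of size $1$. From now on we work over such a domain.

\emph{Step 2: changing lattices.} Let $Q\to\tM_j$ be a fixed smooth projective morphism of relative dimension $s$. Let $\zeta_1,\dots,\zeta_{d+s}$ be fixed divisor classes on $Q$. Suppose that $\zeta_a'\equiv\zeta_a+O(R)$ are nef classes on a model of the pullback of $Q$ to our domain. We claim that
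\begin{equation}\label{eq:bc}
\Bigl|\int\varphi\,T\,\Bigl(\prod\zeta_a'-\prod\zeta_a\Bigr)\Bigr|\ll R^Ct\,p^{j(d-1)}.
\end{equation}
Write the $\zeta_a$ as differences of ample classes, telescope, and apply Lemma~\ref{lem:exchange} to $\varphi$. Then exchange the remaining $\zeta'_a$. Up to a factor $R^C$, we are left with integrals of $T$, the majorant of $\varphi$, classes of size $1$, and a power of a fixed ample class $\zeta$ on $Q$.

Embed $Q$ in $\tM_j\times\mathbb P^N$, where it is cut out by sections of a fixed ample bundle. Over any component of the special fibre it lies in a complete intersection of such sections, of the same dimension. So, against nef classes, the pushforward of $\zeta^{s+a}$ is at most $C\omega_j^a$. Now Lemma~\ref{lem:size} gives \eqref{eq:bc}.

Chern classes are polynomials in Segre classes, and $\iota$ is a multiple of a power of a divisor class. So \eqref{eq:bc}, applied to towers of copies of $\cX$ and of projective bundles, compares the degrees of standard and flag classes for two families of lattices within distance $O(R)$. We need only that $\cO(1)$ on the projective bundle of the second family becomes nef after adding a nef class of the form $(\text{fixed class on }Q)+O(R)$. This holds in both uses below, because the second family is pulled back from a fixed family on the special fibre of some $\tM$, where $\omega$ is ample.

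\emph{Step 3: Frobenius.} Let $\alpha\ne\alpha_{\mathrm{top}}$ be a standard class of degree $d$, and put $\alpha_j=\int\varphi\,T\,\alpha(\cV_j)$. Then $\alpha_0=O(1)$. Comparing $\cV_{j+1}$ with $F^*\cV_j$ by Step 2 gives
\[
\alpha_{j+1}=p^{g+s}\alpha_j+O(R^Ct\,p^{j(d-1)}),\qquad g+s\le d-1,
\]
where $s$ is now the number of factors $\int_X$ in $\alpha$. As $i\le R$, it follows that $|\alpha_i|\ll R^Ct\,p^{i(d-1)}$ for a larger $C$.

\emph{Step 4: flags.} Let $\mathcal F$ be the bundle of all choices of a second set of flags in the fibres of $\cV_i$ along $\Sigma$. Its generic fibre does not depend on $i$. Over our domain all connections are irreducible. So using the second flags defines a map from this generic fibre to $Z$, and then by $\Phi^i$ a family $\cV'_i$ of stable parabolic lattices. Let $\widetilde Y$ be the resulting image in $\widetilde\cN$ of $T\cap\dv\varphi$, taken on a model of $\mathcal F$. It has dimension $d+d'$.

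At time $0$, the isomorphism between $\cV_0'$ and $\cV_0$, up to the twist by the normalizing line, is algebraic and regular away from the zeros of $p\cI$. Its poles, and those of its inverse, have bounded order. Each Frobenius step adds a bounded distance. So up to this twist, $\cV'_i$ and $\cV_i$ are within distance $O(R)$.

By Step 2, the degrees of $\widetilde Y$ in Lemma~\ref{lem:separate} can be computed on $\mathcal F$ using $\cV_i$, with error $O(R^Ct\,p^{i(d-1)})$. Integrating over the flags turns them into universal linear combinations of the degrees of standard classes. The same combinations compute the degrees of $\widetilde\sH$, the specialization of the flag bundle over a smooth Hitchin fibre. Choose $c$ so that the degrees of $\alpha_{\mathrm{top}}$ match. Step 3 and Lemma~\ref{lem:separate} give
\[
\widetilde Y=c\,\widetilde\sH+O(R^Ct\,p^{i(d-1)}).
\]
Finally, intersect with a polynomial of degree $d'$ in the flag classes that has degree one on the product of flag varieties, and push forward to $\cN$. Fibre degrees are preserved under specialization, so $\widetilde Y$ goes to $Y_i$ and $\widetilde\sH$ goes to $\sH$.
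\end{proof}

\begin{cor}\label{cor:gain}
Let $\sigma$ be fixed linear systems of density at least $\beta$. With $\varphi$ as above,
\[
\int_{\{b_i>0\}}\varphi\,T\,\Theta^d\le(1-\beta)\int\varphi\,T\,\Theta^d+O(R^{-1}+R^Ctp^{-i}).
\]
\end{cor}

\begin{proof}
Put $A=p^i\Theta$ and $B=A-[b_i]$. For a small rational $c>0$, the class $B'=B+[\max(b_i-c,0)]$ is nef. By (b), it agrees with $A$ where $b_i>c$, and with $B$ where $b_i\le0$. Hence
\[
\int_{\{b_i>c\}}\varphi\,TA^d+\int_{\{b_i\le0\}}\varphi\,TB^d\le\int\varphi\,TB'^d .
\]
Consider a component that maps onto a $d$-dimensional component $V$ of $\cN$, with $\sigma|_V\ne0$. On it $b_i=-g_i\le0$, and $B$ is the pullback of $1/k$ times the moving part of $\sigma|_V$. So the second integral is at least $\vol_\sigma(Y_i)$. By Proposition~\ref{prop:equi} this is at least $\beta\,\theta^d\cdot Y_i=\beta\int\varphi\,T\theta_i^d$, up to the error term there.

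The classes $A$, $B'$ and $\theta_i$ differ by $O(1)$. By Lemmas~\ref{lem:exchange} and \ref{lem:size}, the integrals of their $d$-th powers against $\varphi T$ differ by $O(R^et\,p^{i(d-1)})$. Divide by $p^{id}$ and let $c\to0$.
\end{proof}

\subsection{Contraction}
The next lemma expresses that $\Phi$ contracts the directions in which $\Theta$ is degenerate. Given $1\le r\le f$, call a class \emph{late} if it is the pullback of a nef class on $Z_r$ of the form $t\Theta+[u]$, where $t\geq0$, $|u|\ll R$, and $u$ does not depend on the flags.

\begin{lem}\label{lem:contract}
Let $S$ be a product of $e-d$ classes, each of which is $\omega_0$, an $H_a$, or late. If at least one is late, then $\int\chi_l\,\Theta^dS\ll R^ep^{-r}$.
\end{lem}

\begin{proof}
By \eqref{eq:classes} we may exchange each $\omega_0$ for $\omega_r$ or $RH_a$. The classes $\Theta$, $H_a$ and the late classes do not depend on the flags. After a proper generically finite base change, they are pulled back from a multisection of $Z$ over $M$, which has dimension $2d$. So any product of $2d+1$ of them vanishes. We may thus assume that at most $d-1$ factors are of the form $H_a$.

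On $Z_r$ put $\rho_k=\frac1{p-1}+\frac1k\log\|\nabla_\partial^k\|$, using the operator norm on $\cV_r$ over a fixed affine open subset of $\cX$. The matrix coefficients of $\nabla_\partial^k$ between generating sections are sections of a power of $\omega_r$ that does not depend on $k$. So $\rho_k$ is a model function with values in $[0,\rho_0]$, and $[\rho_k]+C\omega_r/k$ is nef. As $k$ runs through the powers of two, $\rho_k$ decreases to $\rho$ on the Berkovich space.

Lemmas~\ref{lem:descent} and \ref{lem:D} hold over any complete extension of $K$. They show that $H_a=[\max(2^{a+2}n(p^r\rho\circ\Phi^r-\rho_0),-1)]$. By Dini's theorem this function is the uniform limit on $Z$ of the functions defined in the same way with $\rho_k$. By Lemma~\ref{lem:exchange} we may therefore, with arbitrarily small error, replace each $H_a$ by the pullback of a nef class $o(1)\omega_r+O(p^r)$ on $Z_r$.

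All the factors now come from $Z_r$. The map $\Phi^r$ is injective, so it has degree at most one over each component of a model of $Z_r$, and $\chi_1=1$ on its image. Hence our integral is at most the corresponding integral on $Z_r$, with cutoff $\chi_1$. There $p^r\Theta$ plays the role of $\Theta$. Exchanging the other factors as in Lemma~\ref{lem:size} gives, in total, the bound $R^ep^{-rd}p^{r(d-1)}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Separating the fixed points}
Let $\Gamma$ be the closure of the graph of $(\Phi^i)_{0\le i\le f}$ in the product of the formal completions of the $\tM_i$.

\begin{lem}\label{lem:peak}
For $R\ge f^2$ there is a subset $\cS^\circ\subset\cS(m)$, with complement of proportion $O(f/R)$, with the following property. Every $\cA\subset\cS^\circ$ has a subset $\cA'$ with $|\cA'|\gg|\cA|$, for which there are sections $s_\pi$ on $\Gamma$ of a fixed multiple of $\omega_0+\omega_f$, and an integer $R\le R_1\ll R$, with
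\[
v(s_\pi(z_\pi))=R_1,\qquad s_\pi(z_{\pi'})=0\qquad(\pi\ne\pi'\in\cA').
\]
\end{lem}

\begin{proof}
Choose a representative of each element of $\cS(m)$. Let $c(\pi,\pi')$ be the coefficient of $t^{k_0}$ in $L(X_{\mathbb F_{q^m}}\setminus\Sigma,\pi\otimes\pi'^\vee,t)$, where $k_0=n^2(2g-2+|\Sigma|)+1$. For $\pi\ne\pi'$ the $L$-function is a polynomial of degree $k_0-1$, so $c(\pi,\pi')=0$. For $\pi=\pi'$ it equals $P(t)/(1-q^mt)$, with $\deg P\le k_0$ and $P(q^{-m})\ne0$ by Deligne's bound on weights. So $c(\pi,\pi)\ne0$.

By \cite[Thm.~VII.6]{Laf}, the numbers $c(\pi,\pi)$ are integral away from $p$, have complex absolute values at most $p^{Cf}$, and form a Galois-stable multiset. Their product is thus a non-zero element of $\mathbb Z[1/p]$, and the average of $v(c(\pi,\pi))$ is at most $Cf$. By \S\ref{ss:comp}, each $v(c(\pi,\pi))$ is at least $-Cf$. So the set $\cS^\circ$ defined by $v(c(\pi,\pi))\le R$ has the required size.

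Since $\cX_f=\cX_0$, we can form $W=\mathrm H^0(\cX_0,\mathcal Hom(\cV_0,\cV_f)(N\Sigma))$. For a fixed large $N$ it is a vector bundle on $\tM_0\times\tM_f$. After twisting by a fixed multiple of $\omega_0+\omega_f$, it is generated by fixed sections $\Psi_a$. At $z_{\pi'}$ we can write $\phi^{-1}=\sum\gamma_a\Psi_a$ with $v(\gamma_a)\ge-Cf$.

For a point $y\notin\Sigma$, the identification of $\cV_{f,y}$ with $\cV_{0,F^f(y)}$ is integral on $\Gamma$ after multiplication by $p^{Cf}$. Now use $\sum\gamma_a\Psi_a$, with indeterminates $\gamma_a$, in place of $\phi^{-1}$ in the Euler product. We obtain
\[
p^{Cf}c(\pi,\pi')=\sum_{j=1}^{G}s_{\pi,j}(z_{\pi'})\,\gamma_{\pi',j}.
\]
Here $j$ runs over the monomials of degree $k_0$ in the $\gamma_a$, so $G$ is fixed. The $\gamma_{\pi',j}$ are integral, and the $s_{\pi,j}$ are sections on $\Gamma$ of a fixed multiple of $\omega_0+\omega_f$.

On $\cA\times\cA$ the left side is a diagonal matrix, whose determinant has valuation $\ll R|\cA|$. Expand the determinant multilinearly in the columns, and then by Laplace's rule. For some $j$ we find a minor of $(s_{\pi,j}(z_{\pi'}))$ of size $N'\ge|\cA|/G$ and valuation $\ll RN'$. Its first $\lceil N'/2\rceil$ elementary divisors have valuation $\ll R$. Choose in it a square submatrix of size $\lceil N'/2\rceil$ whose determinant has least valuation. By Cramer's rule, $p^{R_1}$ times its inverse is integral for some $R\le R_1\ll R$. Its columns give $\cA'$, and this multiple of its inverse gives the $s_\pi$.
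\end{proof}

\subsection{Counting}

\begin{prop}\label{prop:count}
Let $\sigma$ be fixed linear systems of density at least $\beta\in(0,1)$. Let $r=\lceil C_2\sqrt f\rceil$, with $C_2$ a sufficiently large constant, and let $f^2\le R\le p^{\sqrt f}$. Let $J\subset[r,f-r]$ be a set of integers with gaps at least $r$. Then the number of $\pi\in\cS^\circ$ such that $\sigma$ is small at $z_\pi$ at all times in $J$ is
\[
\ll R^C(1-\beta)^{|J|}p^{fd}.
\]
\end{prop}

\begin{proof}
Let $\cA$ be the set to be counted, and take $\cA'$, $s_\pi$ and $R_1$ from Lemma~\ref{lem:peak}. Let $I_\pi$ be the ideal of the integral point $z_\pi$ of $\Gamma$. Put
\[
U=\min\Bigl(5R_1,\ \min_{\pi\in\cA'}\bigl(2v(s_\pi)+v(I_\pi)\bigr)\Bigr),\qquad A=C\sum_{i=0}^f\omega_i-[U].
\]
For a fixed large $C$ the class $A$ is semiample, and by \eqref{eq:classes} it has size $p^f$. Put $\varphi_l=\cut_l(\min(D,\min_{i\in J}b_i))$.

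\emph{Step 1: $|\cA'|\le\int\varphi_1A^e$.} On the ball $v(I_\pi)>2R_1$ we have $v(s_\pi)=R_1$, and $v(s_{\pi'})\ge v(I_\pi)$ for $\pi'\ne\pi$. So these balls are disjoint, and on each of them
\[
U=2R_1+u_\pi,\qquad u_\pi=\min(v(I_\pi),3R_1).
\]
A fixed model function is constant on balls of a fixed radius. So for large $f$, the functions $D$ and $b_i$ are constant on our balls, and $\varphi_1=1$ there.

On the normalized blow-up of $(I_\pi,p^{3R_1})$, the class $-[u_\pi]$ is relatively ample and Cartier. A component through the reduction of $z_\pi$ has $u_\pi=3R_1$, and is contracted to a point of $\Gamma$. By (b) it contributes at least $1$ to the integral.

\emph{Step 2.} A majorant of $\varphi_l$ is
\[
H_l+N_l,\qquad N_l=\sum_{i\in J}\bigl(2^lp^i\Theta-[\min(2^lb_i,1)]\bigr).
\]
The class $N_l$ is late and has size $p^{f-r}$. Exchange the $e$ factors $A$ in turn, using the nested cutoffs $\varphi_l$. Up to a constant, each is replaced by one of $p^f\Theta$, $R\omega_0$, $RH_l$ and $RN_l$.

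Terms with more than $d$ factors $\Theta$ vanish. Terms with fewer than $d$ are $\ll R^Cp^{fd-r}$ by Lemma~\ref{lem:size}. Terms with exactly $d$ that contain some $N_l$ satisfy the same bound by Lemma~\ref{lem:contract}. Hence
\[
|\cA|\ll R^Cp^{fd}\Bigl(p^{-r}+\max_T\int\varphi_{e+1}T\,\Theta^d\Bigr).
\]

\emph{Step 3.} List $J$ as $i_1<i_2<\cdots$, and let $\varphi^{(j)}$ be defined like $\varphi_{e+1}$, using only $i_1,\dots,i_j$. It has a majorant of size $p^{i_j}$, where $i_0=0$. Also $\varphi^{(j+1)}\le\varphi^{(j)}$, and $\varphi^{(j+1)}$ vanishes where $b_{i_{j+1}}\le0$.

Apply Corollary~\ref{cor:gain} with the parameter $\lceil p^{\epsilon_1r}\rceil$ in place of $R$, where $\epsilon_1=1/(C+1)$ and $C$ is the exponent in that corollary. We get
\[
\int\varphi^{(j+1)}T\,\Theta^d\le(1-\beta)\int\varphi^{(j)}T\,\Theta^d+O(p^{-\epsilon_1r}).
\]
So the integral in Step 2 is $\ll(1-\beta)^{|J|}+p^{-\epsilon_1r}$. Since $|J|\le f/r$, the first term dominates when $C_2$ is large.
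\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=\lceil p^{\epsilon_2\sqrt f}\rceil$, with $\epsilon_2>0$ small in terms of $X$ and $n$. By Lemma~\ref{lem:peak} it suffices to consider $\pi\in\cS^\circ$.

(ii) Let $\sigma$ be the systems of Corollary~\ref{cor:system}. Choose an absolute $\epsilon_0\in(0,1/4)$ such that
\[
\sum_{j\le2\epsilon_0B}\binom Bj\le(1-\beta_0)^{-B/4}\qquad\text{for all }B.
\]
Put $w=\lceil c_0n^{1/3}\rceil$. For a small absolute $c_0$ and a large absolute $n_0$ we have $c_0n^{1/3}\ge1$ and
\[
\bar t/12-C_{\epsilon_0}(g-1)(nw)^{3/2}\ge1 .
\]
Suppose $\pi$ has width at most $w$. By Proposition~\ref{prop:criterion}, $\sigma$ is small at $z_\pi$ at all but $\epsilon_0f$ times. So there is a residue class modulo $r$, with $B\asymp\sqrt f$ members in $[r,f-r]$, that contains at most $2\epsilon_0B$ exceptions. Apply Proposition~\ref{prop:count} to each residue class and each possible set of exceptions. Each class contributes $\ll R^C(1-\beta_0)^{B/4}p^{fd}$. For $\epsilon_2$ small, the total is at most $e^{-\epsilon\sqrt m}|\cS(m)|$ for some $\epsilon>0$, by \eqref{eq:yu}.

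(i) Suppose that the geometric endomorphisms of $\pi^{\otimes2}$ have dimension at least three. By \S\ref{ss:comp} the same holds for every $F^{i*}\cE$. So the systems of Lemma~\ref{lem:monodromy} are small at $z_\pi$ at all times, and Proposition~\ref{prop:count} bounds the number of such $\pi$ in the same way. For the other $\pi$, Larsen's alternative \cite[Thm.~1.1.6]{Kat} says that the geometric monodromy group contains $\mathrm{SL}_n$ or is finite modulo scalars. In the second case $\pi$ has finite monodromy and width zero, and has been counted in (ii).

(iii) We follow \cite[Prop.~3.1.2]{BL}. Properties (i) and (ii) persist on $U$. So the monodromy Lie algebra of $\pi|_U$ contains the traceless endomorphisms, and has a slope greater than $c_0n^{1/3}$. Suppose that $\pi|_U$ lies in the category generated by the $\mathrm R^ja_*\overline\Q_\ell$ with $j\le c_0n^{1/3}$. Then this Lie algebra is a subquotient of $\bigoplus_j\mathcal End(\mathrm R^ja_*\overline\Q_\ell)$. The Frobenius eigenvalues on $\mathrm R^ja_*\overline\Q_\ell$ are algebraic integers of weight $j$, so its slopes lie in $[0,j]$. Hence all slopes of the Lie algebra are at most $c_0n^{1/3}$, a contradiction.
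\end{proof}

\end{document}
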